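\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cost}{\mathfrak{c}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{On the localized nature of all states of two-dimensional
Hamiltonians in zero and weak magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
One-particle Hamiltonians on the two-dimensional lattice are studied in
the presence of an arbitrary background potential and of Cauchy disorder
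of arbitrarily small strength $\lambda$. Without a magnetic field, it is
shown that the states at all energies are exponentially and dynamically
localized, with a localization length at most $\exp(C\lambda^{-114})$.
The same holds for samples of any shape and for all magnetic fields below
a threshold set by the disorder. In such fields the edge states are
localized, and the Hall conductivity vanishes at every Fermi energy. The
proof rests on an exact law for the loss of conductance caused by
restoring phase coherence at one site.
\end{abstract}

\section{Introduction and summary of results}
\label{sec:intro}

This paper is about non-interacting electrons in two dimensions, with a
fixed amount of disorder and a small or vanishing magnetic field. The
opposite regime, where the disorder is small compared with the cyclotron
energy, is that of the integer quantum Hall effect. There the boundary of
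a sample carries extended states, as predicted by Halperin \cite{Ha} and
proved in \cite{MMP,FGW,DBP}, and each Landau band contains a delocalized
energy \cite{BES,AG,GKS}.

At zero field, the scaling theory of Abrahams, Anderson, Licciardello and
Ramakrishnan \cite{AALR} predicts exponential localization at every
energy, however weak the disorder. If so, the extended states of the Hall
effect must disappear as the field is turned off. Khmelnitskii \cite{Kh}
and Laughlin \cite{La} proposed that they leave any given range of
energies at a non-zero field. We prove both predictions for lattice
electrons whose random potential has a Cauchy component.

The sample is an arbitrary set $\Omega\subset\Z^2$, and the Hamiltonian
on $\ell^2(\Omega)$ is
\begin{equation}
(H\psi)(x)=\sum_{y\in\Omega\setminus\{x\}}h_0(x,y)\,
e^{i\int_y^x\vec A\cdot d\vec s}\,\psi(y)
+\bigl(V_0(x)+\lambda v_x\bigr)\psi(x).
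\label{eq:ham}
\end{equation}
In \eqref{eq:ham}, the hopping $h_0$ is real and symmetric, has finite
range $\ell$, and is normalized by $\sum_y\abs{h_0(x,y)}\le1$. The
integral is along the straight segment, and the magnetic field
$B=\curl\vec A$ of the smooth vector potential need not be constant. The
background $V_0$ is any real function; it may contain an edge potential,
or further disorder independent of $v$. The $v_x$ are independent, with
the Cauchy density $\pi^{-1}(1+v^2)^{-1}$. Nearest neighbour hopping with
$V_0=B=0$ gives the Anderson model in the form considered by Lloyd
\cite{Ll}.

Our main result, Theorem \ref{thm:loc}, is that for every
$0<\lambda\le1$,
\begin{equation}
\E\,\sup_{t\in\R}\abs{e^{-itH}(x,y)}\le L_*\,e^{-\abs{x-y}/L_*},
\qquad L_*=\exp(C\lambda^{-114}),
\label{eq:main}
\end{equation}
provided $\sup\abs B\le1/L_*$. The constant $C$ depends only on $\ell$,
and there is no energy cutoff. Almost surely, $H$ has a complete set of
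exponentially decaying eigenfunctions. For the half-plane this excludes
extended edge states, and for the plane it implies that the Hall
conductivity is identically zero (Corollary \ref{cor:hall}). Since $V_0$
is arbitrary, the result covers every single-site distribution after
convolution with an arbitrarily narrow Cauchy distribution.

Section \ref{sec:scaling} describes the argument informally, and section
\ref{sec:methods} develops the tools. In section \ref{sec:square} we show
that, at zero field, the conductivity of a square sample becomes
arbitrarily small as the sample grows. In section \ref{sec:plane} this is
converted into exponential decay, by a criterion which tolerates a weak
field. Two standard arguments are placed in appendices.

Exponential localization in two dimensions has long been known for strong
disorder and near spectral edges \cite{FS,AM,Ai}. Recently, a preprint of
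OpenAI \cite{OAI} announced pure point spectrum for the nearest neighbour
Anderson model on $\Z^2$ with uniformly distributed potentials, at every
positive disorder. Its announced conclusion is the spectral type. We
treat a different class of distributions, and obtain exponential decay,
dynamical localization and a bound on the localization length, uniformly
in the energy, the sample and the background, and in weak fields. We know
\cite{OAI} only through its statement. Nothing below depends on it, and
we cannot exclude an overlap of methods. On the Hall side, absolutely
continuous edge spectrum has been derived from a non-zero bulk index
\cite{BW}, and recently also in a mobility gap \cite{BY}. The index was
known to vanish at strong disorder; see \cite{PRR}.

Several ingredients are borrowed. The relation between Cauchy disorder
and absorption is due to Lloyd \cite{Ll}, and voltage probes to
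B\"uttiker \cite{Bu}. That a single-channel probe acts, on average, like
a reflection with a random phase is known in mesoscopic physics
\cite{PSFB}. Comparing a square with its subsquares is standard in
homogenization \cite{AKM}. Section \ref{sec:plane} is a form of the
criterion of Thouless \cite{Th}, proved with the fractional moment
techniques of \cite{AM,ASFH,AENSS}. The central new steps are
Propositions \ref{prop:thin} and \ref{prop:loss}.

\section{The scaling argument revisited}
\label{sec:scaling}

This section is only a guide, and the proofs do not use it. In the
scaling theory, the conductance of a square, in units of $e^2/h$,
decreases by a definite amount each time the side is doubled. After
finitely many doublings it is small, and localization sets in. The
decrease is usually obtained as the first term of an expansion. We obtain
it as an inequality.

Make some of the sites absorbing, and think of each as a contact to a
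reservoir. Such a site will be called a probe. If the probes are held at
voltages $f(a)$, the dissipated power is
$\frac12\sum T(a,b)(f(a)-f(b))^2$, where $T$ is the matrix of
transmission probabilities. For a square with an absorbing boundary and a
unit linear voltage drop, this power is a measure of the conductivity.

Now replace one probe by a real Cauchy potential. On average, the effect
on $T$ is exactly that of letting the voltage of this probe float. At
zero field $T$ is symmetric, so the Dirichlet principle applies and the
power goes down. Removing the absorbing walls between small squares thus
shows that the conductivity cannot grow with the size.

A classical conductor could keep a constant conductivity, because with
linear voltages no current need flow into any interior probe. A quantum
conductor cannot. Removing a probe also changes $T$ by a random
interference term, which drives currents into the other probes. To
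quantify this, we first reduce the number of probes without spoiling the
locality of $T$. In two dimensions the conductance of a square is bounded
independently of its size, and so a bounded number of probes suffices.
For such a network, three probes at a time already give a lower bound on
the loss.

\section{Methods and tools}
\label{sec:methods}

\subsection{Probes}

Let $\Lambda\subset\Z^2$ be finite. A Hermitian matrix $h$ on $\Lambda$
is called admissible if it has range $\ell$ and
$\sum_{y\ne x}\abs{h(x,y)}\le1$ for all $x$. Its diagonal is
unrestricted. A state is a function $w$ on $\Lambda$, with
$\gamma=\Im w\ge0$, such that $h-w$ is invertible. The site $x$ is a
\emph{probe} if $\gamma_x>0$, and \emph{closed} otherwise. We set
\begin{equation}
G=(h-w)^{-1},\qquad S=1+2i\gamma^{1/2}G\gamma^{1/2},\qquad
T(a,b)=\abs{S(a,b)}^2 .
\end{equation}
Since $G-G^*=2iG^*\gamma G$, the matrix $S$ is unitary. It is the
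identity on closed sites, and we regard it as indexed by the probes. If
$h$ is real, $S$ is symmetric. We write
\[
r_x=S(x,x),\qquad p_x=1-\abs{r_x}^2=\sum_{a\ne x}T(a,x).
\]

For $\Im w\ge0$, let $P_w$ be the Cauchy distribution with center $\Re w$
and width $\Im w$, a point mass if $w$ is real. To \emph{close} a probe
$x$ is to replace $w_x$ by a sample from $P_{w_x}$. For $F\subset\Lambda$,
$\E_F$ is the expectation over the states obtained from
$w\equiv i\lambda$ by closing all sites outside $F$. For $F=\emptyset$
and a suitable $h$, the matrix $h-w$ is distributed as the restriction of
$H-E$ to $\Lambda$.

\subsection{Moving a probe}

Change $w_x$ to $w_x'$ at a probe $x$, and put
\[
\xi=\frac{w_x'-w_x}{w_x'-\bar w_x},\qquad \zeta=\frac{\xi}{1-\xi r_x}.
\]
Then $\abs\xi\le1$ and $p_x\abs\zeta\le2$. The distribution $P_{w_x}$ of
$w_x'$ corresponds to the uniform distribution of $\xi$ on the unit
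circle. We have $w_x'-w_x=2i\gamma_x\xi/(1-\xi)$ and
$\gamma_x'=\gamma_x(1-\abs\xi^2)/\abs{1-\xi}^2$. The rank one resolvent
formula therefore gives, for $a,b\ne x$,
\begin{gather}
S'(a,b)=S(a,b)+\zeta S(a,x)S(x,b),\qquad
G'(a,x)=\frac{1-\xi}{1-\xi r_x}\,G(a,x),\label{eq:rankone}\\
T'(a,x)=\kappa\,T(a,x),\qquad
\kappa=\frac{1-\abs\xi^2}{\abs{1-\xi r_x}^2}
=1+2\Re(\zeta r_x)-p_x\abs\zeta^2,\label{eq:kappa}
\end{gather}
and likewise for $G'(x,a)$ and $T'(x,a)$.

A \emph{move} at $x$ consists in taking for $\xi$ the position of a
planar Brownian motion, started at $0$ and stopped no later than its exit
from the unit disc. Closing is the move stopped at the exit. Almost
surely $h-w'$ is again invertible. By the Markov property,
$\E P_{w_x'}=P_{w_x}$. This has the following consequence, which we use
throughout. \emph{If a finite sequence of moves ends with a prescribed
set of probes closed, and leaves the others untouched, then the final
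state has the same distribution as if these probes had been closed
independently.} Each move may be chosen in the light of the earlier ones.

If $p_x=0$, the probe is decoupled from all the others. The only move we
then make is to close it, which changes nothing else, and quotients by
$p_x$ are read as zero. If $p_x>0$, then $\zeta$ is a bounded analytic
function of $\xi$, so $\E\zeta=0$. Let
\[
\alpha=p_x\,\E\abs\zeta^2=1-\E\kappa\in[0,1],
\]
so that $\alpha=1$ for closing. From \eqref{eq:rankone} and
\eqref{eq:kappa},
\begin{equation}
\E T'(a,x)=(1-\alpha)T(a,x),\qquad
\E T'(a,b)=T(a,b)+\alpha\,\frac{T(a,x)T(x,b)}{p_x}.
\label{eq:mean}
\end{equation}
The case $a=b$ shows that $\E p_a'\le p_a$ for $a\neq x$.

\subsection{Dissipation}

Here and in section \ref{sec:square}, $h$ is real. For a real function
$f$ on $\Lambda$, let
\begin{gather*}
\D(f)=\tfrac12\sum_{a,b}T(a,b)(f(a)-f(b))^2=\tfrac12\norm{[f,S]}_2^2,\\
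d_x(f)=\sum_aT(a,x)(f(a)-f(x)),\qquad
m_x(f)=\sum_aT(a,x)(f(a)-f(x))^2,
\end{gather*}
where $\norm\cdot_2$ is the Hilbert-Schmidt norm.

\begin{lemma}\label{lem:diss}
For a move at $x$,
\begin{equation}
\E\D'(f)=\D(f)-\alpha\,\frac{d_x(f)^2}{p_x},\qquad
\abs{\D'(f)-\D(f)}\le4\abs\zeta\,m_x(f).
\label{eq:loss}
\end{equation}
\end{lemma}

\begin{proof}
We may take $f(x)=0$. Write $u_a=S(a,x)$, $d=d_x(f)$, $m=m_x(f)$, and let
all sums run over $a,b\ne x$. The number
$\chi=\sum\overline{S(a,b)}f(a)u_af(b)u_b$ satisfies $\abs\chi\le m$.
Unitarity and symmetry give $\sum_b\overline{S(a,b)}u_b=-\bar u_ar_x$.
Hence
\begin{align*}
\tfrac12\sum(f(a)-f(b))^2\,\overline{S(a,b)}u_au_b&=-r_xm-\chi,\\
\tfrac12\sum(f(a)-f(b))^2\,\abs{u_a}^2\abs{u_b}^2&=p_xm-d^2 .
\end{align*}
The terms of $\D(f)$ involving $x$ change by $(\kappa-1)m$. By
\eqref{eq:rankone} and \eqref{eq:kappa},
\[
\D'(f)-\D(f)=-2\Re(\zeta\chi)-\abs\zeta^2d^2 .
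\]
Both claims follow, since $d^2\le p_xm$ and $p_x\abs\zeta\le2$.
\end{proof}

Suppose that $\Lambda$ is a square of side $R$, and let $X=(X_1,X_2)$ be
the position divided by $R$ and shifted into $[0,1]^2$. When $f$ is
omitted, we mean $f=X$: thus $\D=\D(X_1)+\D(X_2)$,
$m_x=m_x(X_1)+m_x(X_2)$ and $d_x=(d_x(X_1),d_x(X_2))$. Note that
\begin{equation}
\D=\tfrac12\sum_xm_x,\qquad R^{-2}p_x\le m_x\le2p_x .
\label{eq:range}
\end{equation}
For a function $\varphi\ge0$ on $\Lambda$, let
$\D_\varphi=\frac12\sum_x\varphi(x)m_x$, and let $\Lip\varphi$ be its
Lipschitz constant with respect to $X$. The \emph{cost} of a move at $x$
is
\[
\cost=\alpha\,m_x^{3/2}p_x^{-1/2}.
\]

\begin{lemma}\label{lem:cost}
For a move of cost $\cost$,
\[
\E\D'^2\le\D^2+23\,\cost,\qquad
\E\D_\varphi'\le\D_\varphi+\tfrac32(\Lip\varphi)\,\cost .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:diss}, $\D'$ has mean at most $\D$ and variance at most
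$16\alpha m_x^2/p_x\le16\sqrt2\,\cost$. For the second claim, write
$\D_\varphi=\frac12\sum T(a,b)\omega(a,b)$ with
$\omega(a,b)=\frac12(\varphi(a)+\varphi(b))\abs{X(a)-X(b)}^2$. By
\eqref{eq:mean},
\[
\E\D_\varphi'-\D_\varphi=\frac{\alpha}{2p_x}\sum_{a,b\ne x}T(a,x)T(b,x)
\bigl[\omega(a,b)-\omega(a,x)-\omega(b,x)\bigr].
\]
With $\hat a=X(a)-X(x)$ and $\hat b=X(b)-X(x)$, the bracket equals
\[
-(\varphi(a)+\varphi(b))\,\hat a\cdot\hat b
+\tfrac12\abs{\hat a}^2(\varphi(b)-\varphi(x))
+\tfrac12\abs{\hat b}^2(\varphi(a)-\varphi(x)).
\]
This is at most $-2\varphi(x)\,\hat a\cdot\hat b+\frac32(\Lip\varphi)
(\abs{\hat a}^2\abs{\hat b}+\abs{\hat a}\abs{\hat b}^2)$. The first term
sums to $-2\varphi(x)\abs{d_x}^2\le0$. For the second, use
$\sum_bT(b,x)\abs{\hat b}\le(p_xm_x)^{1/2}$.
\end{proof}

\subsection{Absorbing walls}

From now on $0<\lambda\le1$, and $C,c$ denote positive constants
depending only on $\ell$. Ranges and distances to sets are measured in
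the maximum norm. The first estimate is of Combes-Thomas type \cite{CT}.

\begin{lemma}\label{lem:CT}
Suppose that $\Lambda$ is a square of side $R$, and that $w_y=i\lambda$
at all sites within distance $\rho\ge\ell$ of $x$. Then
$R^2m_x\le C\lambda^{-2}+CR^2e^{-c\lambda\rho}$.
\end{lemma}

\begin{proof}
Let $\psi=G\delta_x$ and
$g(y)=\exp\bigl(2\mu\min\{\abs{y-x}_\infty,\rho-\ell\}\bigr)$, where
$\sinh\mu\ell=\lambda/2$. The imaginary part of
$(g\psi,(h-w)\psi)=\overline{\psi(x)}$ is
\[
\sum_y\gamma_yg(y)\abs{\psi(y)}^2=\Im\psi(x)+\Im(\psi,gh\psi).
\]
The last term involves only bonds across which $g$ changes. Both ends of
such a bond have $\gamma=\lambda$, and
$\abs{g(y)-g(y')}\le\lambda(g(y)g(y'))^{1/2}$. That term is therefore at
most half of the left side. It follows that $\abs{\psi(x)}\le2/\lambda$
and $\sum_{y\neq x}T(y,x)g(y)\le16$, which implies the claim.
\end{proof}

If $w\equiv i\lambda$, we may let $\rho\to\infty$ and get
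$\D\le\sigma_*:=C\lambda^{-2}$, where we take $\sigma_*\ge1$. By Lemma
\ref{lem:diss},
\begin{equation}
\E_F\D\le\sigma_*\qquad\text{for every }F .
\label{eq:apriori}
\end{equation}

Let $\tilde h=h-\Gamma$ be obtained by deleting some bonds, all of whose
end points have $w=i\lambda$. Quantities formed with $\tilde h$ carry a
tilde. We have $\norm\Gamma\le1$, and the resolvent equation, for which
$h$ need not be real, becomes
\begin{equation}
S-\tilde S=\frac i{2\lambda}(S-1)\Gamma(\tilde S-1)
=\frac i{2\lambda}(\tilde S-1)\Gamma(S-1).
\label{eq:cut}
\end{equation}

Fix an integer $L_0\ge\max\{2\ell,\lambda^{-2}\}$. The \emph{frame} of a
square consists of its sites within distance $L_0$ of its complement in
$\Z^2$. For a weight $\omega$, put
$\D[\omega]=\frac12\sum T(a,b)\omega(a,b)$.

\begin{lemma}\label{lem:wall}
Let a square of side $R$ be tiled by squares of side $L\ge L_0$, let $F$
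contain the frames of all the tiles, and let $\tilde h$ be $h$ without
the bonds between different tiles. Assume $R^2\le e^{c\lambda L_0}$. If
$0\le\omega(a,b)\le\abs{X(a)-X(b)}^2$, then
\[
\E_F\D[\omega]\le\E_F\tilde\D[\omega]+\beta,\qquad
\beta:=C\lambda^{-3}L_0^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $Z$ be the set of sites within distance $\ell$ of another tile, so
that $\abs Z\le4\ell R^2/L$. Lemma \ref{lem:CT} applies at each $x\in Z$
with $\rho=L_0-\ell$, and gives $m_x,\tilde m_x\le C\lambda^{-2}R^{-2}$.
Also $\norm{[X_j,\Gamma]}_2^2\le\ell^2\abs ZR^{-2}$. Commuting $X_j$ with
the three factors in \eqref{eq:cut}, we find
\[
\norm{[X_j,S-\tilde S]}_2\le C\lambda^{-2}\abs Z^{1/2}R^{-1}
\le C\lambda^{-2}L_0^{-1/2}.
\]
Since $\D[\omega]^{1/2}$ is a seminorm of $S$, it exceeds
$\tilde\D[\omega]^{1/2}$ by at most $C\lambda^{-2}L_0^{-1/2}$. Square,
and use \eqref{eq:apriori} for $\tilde h$.
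\end{proof}

\section{The conductivity of large square samples}
\label{sec:square}

Let $M=400$ and $L_k=M^kL_0$. The conductivity at the $k$-th scale is
\[
\sigma_k=\sup_h\E_F\D,
\]
where $\Lambda$ is a square of side $L_k$, $F$ is its frame, and the
supremum is over all real admissible $h$. It therefore covers all
energies, backgrounds and shapes of the sample.

\begin{theorem}[Decay of the conductivity]\label{thm:cond}
Let $0<\tau\le1$ and $\eta=\tau^{16}\lambda^{48}$, and take
$L_0=\lceil C\lambda^{-6}\eta^{-2}\rceil$ with $C$ large enough. Then
$\sigma_k\le\tau$ for some $k\le C\lambda^{-2}\eta^{-1}$. Moreover, Lemma
\ref{lem:wall} applies for $R\le L_{k+1}$, with $\beta\le\tau$.
\end{theorem}

The plan is to pass from $\sigma_k$ to $\sigma_{k+1}$ by closing the
walls between tiles, and to bound the resulting loss from below. We are
free to do the closing by any sequence of moves. Proposition
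\ref{prop:thin} provides cheap moves which leave few probes. Proposition
\ref{prop:loss} shows that few probes cannot be closed without loss,
unless the dissipation sits at the boundary. In both, $\Lambda$ is a
square, and the probes are divided into a set $I$ to be closed and a set
$O$ to be kept.

\begin{prop}\label{prop:thin}
Start from a possibly random state, with $e=\E\D$.
\begin{enumerate}
\item[(a)] All probes in $I$ can be closed at an expected total cost of
at most $23\,e$.
\item[(b)] For $0<\epsilon<1$, there is a sequence of moves in $I$, of
expected total cost at most $22\sqrt\epsilon\,e$, after which the number
$N$ of probes left in $I$ satisfies $\E N\le2\epsilon^{-5/2}e$.
\end{enumerate}
\end{prop}

\begin{proof}
We first close the probes with the shortest hops. Let $0<\epsilon\le2$
and $\epsilon_j=4^{-j}\epsilon$, and choose $j_0$ with
$\epsilon_{j_0+1}\le R^{-2}$. We go through the stages
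$j=j_0,j_0-1,\dots,0$. In stage $j$, we close probes $x\in I$ with
$m_x\le\epsilon_jp_x$, one at a time, until there are none. The
quantities $m_x$ and $p_x$ always refer to the current state.

Let $\Pi$ be the sum of $p_x$ over the probes remaining in $I$. At the
start of stage $j$ they all satisfy $p_x\le m_x/\epsilon_{j+1}$; for the
first stage this is \eqref{eq:range}. Since $\E\D$ never increases,
$\E\Pi\le2e/\epsilon_{j+1}$ at that time. By \eqref{eq:mean}, closing $x$
lowers $\Pi$ by at least $p_x$ on average, and it costs at most
$\epsilon_j^{3/2}p_x$. The expected cost of all stages is thus at most
\[
\sum_{j\ge0}\epsilon_j^{3/2}\,\frac{2e}{\epsilon_{j+1}}=16\sqrt\epsilon\,e,
\]
and at the end $\E\Pi\le2e/\epsilon$. For $\epsilon=2$ no probe of $I$ is
left, by \eqref{eq:range}. This proves (a).

For (b), there may remain many probes with small $p_x$. Let
$\theta=\epsilon^{3/2}$, and visit each remaining probe of $I$ once. If
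$p_x\ge\theta$, do nothing, and if $p_x=0$, close it. Otherwise, run the
Brownian motion until the probe is closed or
\[
p_x'=\kappa p_x=1-\Bigl|\frac{\xi-\bar r_x}{1-\xi r_x}\Bigr|^2
\]
reaches $\theta$. Up to that time $\log(1-p_x')$ is a bounded harmonic
function of $\xi$. The probe therefore survives with probability
$q=\log(1-p_x)/\log(1-\theta)\le p_x/\theta$, and
\[
1-\alpha=\frac{q\theta}{p_x}\ge\frac{\theta}{-\log(1-\theta)}\ge1-\theta .
\]
By \eqref{eq:range}, the move costs at most $2^{3/2}\theta p_x$. Moves at
other sites do not increase $\E p_x$, so the values of $p_x$ at the times
of the visits have an expected sum of at most $2e/\epsilon$. The visits
thus cost at most $6\sqrt\epsilon\,e$ on average, and
$\E N\le2e/(\epsilon\theta)$.
\end{proof}

\begin{prop}\label{prop:loss}
Consider a fixed state with $N$ probes in $I$, and let $\delta$ be the
expected decrease of $\D$ when all of them are closed. If $\varphi\ge0$
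equals $1$ on $O$, then
\[
\D\le4\D_\varphi+8N^3\delta^{1/4}.
\]
\end{prop}

\begin{proof}
Let $f$ be $X_1$ or $X_2$, and
\[
J=[f,S],\qquad Y=S^*J=S^*fS-f .
\]
The matrix $Y$ is Hermitian, $\norm Y\le1$, and $Y(x,x)=d_x(f)$. We write
matrix elements with subscripts. By Lemma \ref{lem:diss}, closing $x$
loses at least $Y_{xx}^2$ on average, and the probes may be closed in any
order. Hence, for distinct $x,a\in I$,
\begin{equation}
Y_{xx}^2\le\delta,\qquad\E\,{Y'_{xx}}^{2}\le\delta,
\label{eq:diag}
\end{equation}
where the prime refers to the state after closing $a$.

To compute $Y'$, let $\psi_x=\delta_x+\zeta S_{ax}\delta_a$ for $x\ne a$.
By \eqref{eq:rankone} and $\abs\xi=1$,
$S\psi_x=S'\delta_x+\bar\xi\zeta S_{ax}\delta_a$. The contributions of
the site $a$ to $(S\psi_x,fS\psi_y)$ and to $(\psi_x,f\psi_y)$ cancel, so
that
\begin{equation}
Y'_{xy}=(\psi_x,Y\psi_y)=Y_{xy}+\zeta Y_{xa}S_{ay}
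+\bar\zeta\,\bar S_{ax}Y_{ay}+\abs\zeta^2\bar S_{ax}S_{ay}Y_{aa}.
\label{eq:Y}
\end{equation}

\emph{Two probes.} Put $y=x$ in \eqref{eq:Y}, multiply by $\bar\xi$, and
average. If $p_a>0$, we have $\E\bar\xi\zeta=1$, $\E\bar\xi\bar\zeta=0$
and $\abs{S_{ax}}^2\,\E\abs\zeta^2\le1$. With \eqref{eq:diag} this gives
\begin{equation}
\abs{S_{ax}Y_{xa}}\le2\sqrt\delta ,
\label{eq:two}
\end{equation}
which is trivial if $p_a=0$.

\emph{Three probes.} Let $x,y,a\in I$ be distinct, let
$q=\abs{S_{ax}S_{ay}}$, and close $a$. Both $\abs\zeta\abs{S_{ax}}^2$ and
$\abs\zeta\abs{S_{ay}}^2$ are at most $2$. So \eqref{eq:diag},
\eqref{eq:Y} and \eqref{eq:two} imply
$q\abs{Y'_{xy}-Y_{xy}}\le12\sqrt\delta$. We also apply \eqref{eq:two} to
the pair $x,y$ in the new state, whose remaining loss $\delta'$ satisfies
$\E\delta'\le\delta$. Together,
\[
q\,\abs{S'_{yx}}\,\abs{Y_{xy}}\le2\sqrt{\delta'}+12\sqrt\delta .
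\]
By \eqref{eq:mean}, $\E\abs{S'_{yx}}^2\ge q^2$. Taking the $L^2$ norm in
$\xi$, we obtain $q^2\abs{Y_{xy}}\le14\sqrt\delta$.

All the matrix elements have modulus at most $1$. The last bound,
together with \eqref{eq:diag} if $y=x$ and \eqref{eq:two} if $y=a$,
therefore shows that
\begin{equation}
\abs{S_{ax}S_{ay}Y_{yx}}\le4\delta^{1/4}
\qquad(a,x,y\in I,\ a\ne x).
\label{eq:three}
\end{equation}

\emph{Summation.} Split $J=J_0+J_1$, where $J_0=1_IJ1_I$. Then
$\norm{1_OY}_2=\norm{Y1_O}_2=\norm{J1_O}_2\le\norm{J_1}_2$. Since $J=SY$
and $\abs{J_{ax}}\le\abs{S_{ax}}$, with $J_{xx}=0$, \eqref{eq:three}
gives
\[
\norm{J_0}_2^2=\operatorname{tr}J_0^*S1_IY+\operatorname{tr}J_0^*S1_OY
\le4N^3\delta^{1/4}+\norm{J_0}_2\norm{J_1}_2 .
\]
Hence $2\D(f)=\norm J_2^2\le8N^3\delta^{1/4}+2\norm{J_1}_2^2$. Finally,
add the inequalities for $X_1$ and $X_2$. The two values of
$\norm{J_1}_2^2$ add up to at most $2\sum_{x\in O}m_x\le4\D_\varphi$.
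\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
We show that there is a constant $c_1\le1$ such that
\begin{equation}
\sigma_{k+1}>\tau\quad\Longrightarrow\quad
\sigma_{k+1}\le\sigma_k-c_1\eta ,
\label{eq:step}
\end{equation}
as long as Lemma \ref{lem:wall} applies at $R=L_{k+1}$ with $\beta$ a
sufficiently small multiple of $\eta$. As $\sigma_0\le\sigma_*$, at most
$1+\sigma_*/(c_1\eta)$ steps are then needed. For this many steps,
$\log R\le\log L_0+C\lambda^{-2}\eta^{-1}$, so our choice of $L_0$
ensures both conditions.

We may assume $\sigma_k<2\sigma_{k+1}$, since otherwise \eqref{eq:step}
is clear. Let $\Lambda$ have side $L_{k+1}$ and frame $O$, and choose $h$
with $\E_O\D\ge\sigma_{k+1}-\beta$. Tile $\Lambda$ by $M^2$ squares of
side $L_k$, let $F\supset O$ be the union of their frames, and put
\[
I=F\setminus O,\qquad e=\E_F\D,\qquad\Delta=e-\E_O\D\ge0 .
\]
After the bonds between tiles are deleted, $\tilde\D$ is the arithmetic
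mean of the dissipations of the tiles, each in its own units of length.
Lemma \ref{lem:wall} thus gives
\begin{equation}
\sigma_{k+1}-\beta\le e-\Delta,\qquad e\le\sigma_k+\beta .
\label{eq:sandwich}
\end{equation}
In particular $e\ge\tau/2$. It remains to prove $\Delta\ge c\eta$, and
for this we may assume $\Delta\le e/10$.

Choose $0\le\varphi\le1$ equal to $1$ on the outermost layer of tiles and
to $0$ inside the second layer, with $\Lip\varphi\le M$. The two layers
contain at most $8M$ tiles. By Lemma \ref{lem:wall}, for
$\beta\le\tau/200$,
\[
\E_F\D_\varphi\le\frac{8\sigma_k}M+\beta\le\frac{\sigma_{k+1}}{25}+\beta
\le\frac e{20}.
\]
Apply Proposition \ref{prop:thin}(b), with the numerical constant
$\epsilon$ defined by $33M\sqrt\epsilon=1/20$. By Lemmas \ref{lem:diss}
and \ref{lem:cost}, the resulting random state satisfies
\begin{equation}
\E\D\ge e-\Delta\ge\frac{9e}{10},\qquad\E\D_\varphi\le\frac e{10},\qquad
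\E N\le Ce,\qquad\E\delta\le\Delta ,
\label{eq:reduced}
\end{equation}
with $\delta$ as in Proposition \ref{prop:loss}.

We must exclude that the dissipation comes from rare states with many
probes. Our state can be reached from $w\equiv i\lambda$, where
$\D\le\sigma_*$, by using first part (a) and then part (b) of Proposition
\ref{prop:thin}. The expected cost is at most $45\sigma_*$, so Lemma
\ref{lem:cost} gives $\E\D^2\le C\sigma_*^2$. By the Schwarz and Markov
inequalities,
\[
\E\bigl(\D\,1_{N>K}\bigr)\le C\sigma_*(e/K)^{1/2}\le e/4
\qquad\text{for }K=C\sigma_*^2/e .
\]
On the event $N\le K$ we use Proposition \ref{prop:loss}. With
\eqref{eq:reduced},
\[
\frac e2\le\E(\D-4\D_\varphi)\le\frac e4+8K^3\Delta^{1/4}.
\]
Thus $\Delta\ge c\,e^{16}\sigma_*^{-24}\ge c\eta$, and \eqref{eq:step}
follows from \eqref{eq:sandwich}.
\end{proof}

\section{The plane and the half-plane}
\label{sec:plane}

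We return to the Hamiltonian \eqref{eq:ham}, on an arbitrary sample
$\Omega$ and with a magnetic field.

\subsection{Exponential localization}

\begin{theorem}[Localization at all energies]\label{thm:loc}
Let $0<\lambda\le1$ and $L_*=\exp(C\lambda^{-114})$, with $C$ depending
only on $\ell$. If $\sup\abs B\le1/L_*$, then for all $x,y\in\Omega$ and
$z\notin\R$,
\begin{align}
\E\,\abs{(H-z)^{-1}(x,y)}^{1/3}&\le L_*e^{-\abs{x-y}/L_*},\label{eq:fm}\\
\E\sup_{\abs g\le1}\abs{g(H)(x,y)}&\le L_*e^{-\abs{x-y}/L_*},\label{eq:dl}
\end{align}
where the supremum is over Borel functions on $\R$. Almost surely, $H$
has an orthonormal basis of exponentially decaying eigenfunctions.
\end{theorem}

The case $\lambda>1$ reduces to $\lambda=1$, by moving an independent
Cauchy potential of width $\lambda-1$ into $V_0$.

Theorem \ref{thm:cond} makes the conductance of an annulus smaller than a
constant, but not smaller than a power of its size. We therefore need a
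finite-size criterion which loses no such power. Let $s=1/3$ and
$\tau=c\lambda^4$, let $L=L_k$ be the scale given by Theorem
\ref{thm:cond}, and tile $\Z^2$ by squares of side $L$. For $n\ge1$,
define
\[
u(n)=\sup\E_{U\cup\{y\}}\norm{S(y,U)}^s\le1 .
\]
Here $S(y,U)$ is a row vector. The supremum is over finite $\Lambda$,
over all $h$ with the hopping terms of \eqref{eq:ham} for a field
$\abs B\le B_0$ and with any real diagonal, over subsets $U$ of a tile
$Q$, and over sites $y$ with $\dist(y,Q)\ge nL$.

\begin{prop}\label{prop:crit}
If the constants in $\tau=c\lambda^4$ and $B_0=c\lambda^3L^{-13}$ are
small enough, then $u(n)\le\frac12u(n-2)$ for all $n\ge3$.
\end{prop}

\begin{proof}
Let $\hat Q$ be the square of nine tiles centered at $Q$. Adding isolated
sites, we may assume $\hat Q\subset\Lambda$. Let $W_1$ be the set of
sites of $\hat Q$ within distance $\ell$ of its complement, $W_2$ the set
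of sites of $\Lambda\setminus\hat Q$ within distance $\ell$ of $\hat Q$,
and $W=W_1\cup W_2$. Let $S$ be the scattering matrix with the probes
$U\cup W\cup\{y\}$. Deleting the bonds between $\hat Q$ and its
complement gives $\tilde S=S_1\oplus S_2$, with independent summands. Put
\[
t_1=\norm{S_1(W_1,U)}_2,\qquad t_2=\norm{S_2(y,W_2)} .
\]

\emph{Closing the ring.} The two forms of \eqref{eq:cut} imply
\[
\norm{S(W,U)}_2\le\frac{2t_1}\lambda,\qquad
\norm{S(y,W)}\le\frac{2t_2}\lambda,\qquad
\norm{S(y,U)}\le\frac{t_1t_2}{\lambda^2}.
\]
Close all of $W$, and let $\Xi$ be the diagonal matrix of the phases
$\xi$. The resolvent equation gives the matrix form of
\eqref{eq:rankone},
\[
S'(y,U)=S(y,U)+S(y,W)\,\Xi\,\bigl(1-S(W,W)\Xi\bigr)^{-1}S(W,U).
\]
The distribution of $\Xi$ is invariant under multiplication by a common
phase. Averaging over this phase with Lemma \ref{lem:kolm}(a) of appendix
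\ref{app:frac}, we get
\begin{equation}
\E\norm{S'(y,U)}^s\le C\lambda^{-2s}\,\E t_1^s\;\E t_2^s .
\label{eq:product}
\end{equation}

\emph{The outer factor.} The set $W_2$ is the union of its intersections
$U_j$ with the $16$ tiles around $\hat Q$. These tiles are at distance at
least $(n-2)L$ from $y$, and $t_2^s\le\sum_j\norm{S_2(y,U_j)}^s$. By
\eqref{eq:rankone}, the $j$-th term is a subharmonic function of the
parameter $\xi$ of any probe in $W_2\setminus U_j$. Closing these probes
can thus only increase its expectation, and $\E t_2^s\le16\,u(n-2)$.

\emph{The inner factor.} Suppose first that $h$ is real on $\hat Q$, and
let $f(a)=\max\{0,1-\dist(a,Q)/(L-\ell)\}$. Then $f=1$ on $Q$ and $f=0$
on $W_1$, so $t_1^2=\D(f)$. Let $F$ consist of $Q$ and the frames of the
other eight tiles of $\hat Q$. Since $F\supset U\cup W_1$, Lemma
\ref{lem:diss} gives $\E t_1^2\le\E_F\D(f)$. We apply Lemma
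\ref{lem:wall} to $\omega(a,b)=(f(a)-f(b))^2/36$. The tile $Q$ does not
contribute to $\tilde\D[\omega]$, so
\[
\E t_1^2\le36(\sigma_k+\beta)\le72\,\tau .
\]
In general, a gauge transformation on $\hat Q$ brings $h$ within $CB_0L$,
in norm, of a real admissible $h^0$. The two scattering matrices then
differ in Hilbert-Schmidt norm by at most
$C\lambda B_0L\norm G_2\norm{G^0}_2$. By Lemma \ref{lem:kolm}(b),
$\E\norm G_2^{2s}\le CL^4\lambda^{-2s}$, and likewise for $G^0$. Hence
\[
\E t_1^s\le(72\tau)^{s/2}+C(B_0L/\lambda)^sL^4 .
\]
For our $\tau$ and $B_0$ this is a small multiple of $\lambda^{2s}$, and
\eqref{eq:product} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
With $\tau=c\lambda^4$ we have $\eta=c\lambda^{112}$. So
$k\le C\lambda^{-114}$, and both $L$ and $1/B_0$ are at most
$\exp(C\lambda^{-114})$.

Take $U=\{x\}$ in the definition of $u$, so that
$\norm{S(y,U)}=2\lambda\abs{G(y,x)}$. By \eqref{eq:rankone}, closing $x$
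multiplies $G(y,x)$ by $(1-\xi)/(1-\xi r_x)$, whose $s$-th absolute
moment is bounded by a constant. The same is true for $y$. Proposition
\ref{prop:crit}, and Lemma \ref{lem:kolm}(b) at short distances, now give
\begin{equation}
\E\abs{(H_\Lambda-E)^{-1}(y,x)}^s\le C\lambda^{-s}\,2^{-\abs{x-y}_\infty/(2L)}
\label{eq:finite}
\end{equation}
for the restriction $H_\Lambda$ of $H$ to any finite
$\Lambda\subset\Omega$, and all real $E$. By subharmonicity, the $s$-th
power of the modulus of the Green function at $z\notin\R$ is at most the
Poisson integral of its boundary values. So \eqref{eq:finite} holds at
$z$ too. Strong resolvent convergence and Fatou's lemma give
\eqref{eq:fm}. The bound \eqref{eq:dl}, with a larger constant in $L_*$,
is derived from \eqref{eq:finite} in appendix \ref{app:dyn}.

By \eqref{eq:dl}, almost surely $\sup_g\abs{g(H)(y,x)}$ decays
exponentially in $y$, for each $x$. The RAGE theorem then shows that the
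spectrum is pure point. The vectors $1_{\{E\}}(H)\delta_x$ decay
exponentially and span the eigenspaces, and orthonormalizing them gives
the required basis.
\end{proof}

\subsection{Edge states and the Hall conductivity}

Let $\Omega$ be a half-plane, or let $V_0$ contain a confining wall of
any steepness. Theorem \ref{thm:loc} says that for $\abs B\le1/L_*$ there
is no continuous spectrum, and that a wave packet started at the edge
stays near its starting point for all times. This is in contrast with the
edge states of \cite{FGW}. The bulk counterpart is the following.

\begin{corollary}\label{cor:hall}
Let $\Omega=\Z^2$, let $h_0$ be translation invariant, and let the
$V_0(x)$ be independent and identically distributed, and independent of
$v$. If $B$ is constant and $\abs B\le1/L_*$, the Hall conductivity
vanishes at every Fermi energy.
\end{corollary}

\begin{proof}
Let $P$ be the spectral projection of $H$ on $(-\infty,E]$. In units of
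$e^2/h$, and up to a sign convention,
\[
\sigma_H(E)=2\pi i\,\E\sum_{x,y}P(0,x)P(x,y)P(y,0)\,(x_1y_2-x_2y_1).
\]
By \cite{AG} (see also \cite{BES}), this is an integer whenever
$\sum_x\abs x\,(\E\abs{P(0,x)}^q)^{1/q}$ is finite for some $q>2$. That
condition holds for all $E$, by \eqref{eq:dl}. The same bound dominates
the sum, uniformly in $E$. Each fixed $E$ is almost surely not an
eigenvalue, because the potential has a bounded density. So $\sigma_H$ is
continuous, and it tends to $0$ as $E\to-\infty$.
\end{proof}

We close with a discussion of the assumptions. The dimension was used in
\eqref{eq:apriori}, and through it in the bound on the number of probes.
The symmetry of $T$ was used in Lemma \ref{lem:diss}. In a magnetic
field, the square in \eqref{eq:loss} is replaced by a product of two
different currents, which has no sign. This is why the field enters only
as a perturbation at the scale $L$. A restriction on the field is to be
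expected, since the Hall effect does occur at fixed field and weak
disorder \cite{GKS,PRR}.

The Cauchy component is essential for our proof, through $\E\zeta=0$. We
do not treat bounded or Gaussian potentials without such a component, nor
continuum Hamiltonians. The exponent $114$ is far from optimal. For the
Lloyd model, the scaling theory suggests that the logarithm of the
localization length is of order $1/\lambda$.

\appendix

\section{Fractional moments}
\label{app:frac}

The following bounds are of a well-known type \cite{AM,AENSS}. What
matters here is that the constants do not depend on the size of the
matrices.

\begin{lemma}\label{lem:kolm}
Let $0<q<1$.
\begin{enumerate}
\item[(a)] Let $K$ be a contraction, $\phi$ a vector and $A$ a matrix. If
$z$ is uniformly distributed on the unit circle, then
\[
\E\norm{\phi^*(1-zK)^{-1}A}^q\le C_q\norm\phi^q\norm A_2^q .
\]
\item[(b)] $\E_F\abs{G(x,y)}^q\le C_q\lambda^{-q}$ for all admissible $h$
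and all $F$, $x$, $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Phi$ is analytic in the unit disc with $\Re\Phi\ge0$, then
$\Re\Phi^q\ge\abs\Phi^q\cos(\pi q/2)$. This gives Kolmogorov's inequality
$\E\abs{\Phi(z)}^q\le\abs{\Phi(0)}^q/\cos(\pi q/2)$.

For (a), apply it to $(\phi,(1-zK)^{-1}\phi)$ and polarize, to get
$\E\abs{(\phi,(1-zK)^{-1}\psi)}^q\le C_q\norm\phi^q\norm\psi^q$. Now take
$\psi=Ag$, with $g$ a standard complex Gaussian vector. The average over
$g$ of the left side is a fixed multiple of the quantity to be bounded,
and that of $\norm{Ag}^q$ is at most $\norm A_2^q$.

For (b), condition on the sites other than $x$ and $y$. Give those of
$x,y$ which are to be closed the parameters $z\xi_x$, $z\xi_y$. For
$\phi$ supported on $\{x,y\}$, the function $-i(\phi,G\phi)$ is analytic
in $\abs z<1$, with non-negative real part. At $z=0$ its modulus is at
most $\norm\phi^2/\lambda$, because $\Im G=G^*\gamma G$. Apply
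Kolmogorov's inequality and polarize.
\end{proof}

\section{From the resolvent to the dynamics}
\label{app:dyn}

We follow the rank one argument of \cite{Ai}. In finite volume, let
$\psi_n$ be the normalized eigenvectors of $H_\Lambda$ in the cyclic
subspace of $\delta_x$, with eigenvalues $E_n$. For $\mathcal J\subset\R$
put $Q(\mathcal J)=\sum_{E_n\in\mathcal J}\abs{\psi_n(x)\psi_n(y)}$. Then
$\abs{g(H_\Lambda)(y,x)}\le Q(\R)$ for $\abs g\le1$.

Let $V=\lambda v_x$, and let $\rho$ be its density. There are rational
functions $\Sigma$ and $\Theta$, independent of $V$, with
\[
(H_\Lambda-E)^{-1}(x,x)=\frac1{V-\Sigma(E)},\qquad
(H_\Lambda-E)^{-1}(y,x)=\frac{\Theta(E)}{V-\Sigma(E)} .
\]
The $E_n$ are the solutions of $\Sigma(E)=V$. The residues give
$\abs{\psi_n(x)}^2=1/\Sigma'(E_n)$ and $\psi_n(y)=\Theta(E_n)\psi_n(x)$.
Changing variables from $V$ to $E$,
\[
\int\rho(V)\sum_{E_n\in\mathcal J}\abs{\psi_n(x)}^{2-s}\abs{\psi_n(y)}^s\,dV
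=\int_{\mathcal J}\rho(\Sigma(E))\abs{\Theta(E)}^s\,dE .
\]
For real $\Sigma$, we have
$\rho(\Sigma)\le C\lambda^{s-1}\int\rho(V)\abs{V-\Sigma}^{-s}dV$. The
Schwarz inequality and
$\sum_n\abs{\psi_n(x)}^s\abs{\psi_n(y)}^{2-s}\le1$ then yield
\[
\bigl(\E Q(\mathcal J)\bigr)^2\le C\lambda^{s-1}\int_{\mathcal J}
\E\abs{(H_\Lambda-E)^{-1}(y,x)}^s\,dE .
\]

Take $\mathcal J=[V_0(x)-K,V_0(x)+K]$ with $K\ge1$. Since
$\norm{(H_\Lambda-V_0(x))\delta_x}\le1+\abs V$, the spectral measure of
$\delta_x$ gives to $\R\setminus\mathcal J$ an expected weight of at most
$CK^{-1/2}$. So $\E Q(\R\setminus\mathcal J)\le CK^{-1/4}$. With
\eqref{eq:finite} and $K=2^{\abs{x-y}_\infty/(4L)}$, we obtain
\[
\E Q(\R)\le C\lambda^{-1/2}\,2^{-\abs{x-y}_\infty/(16L)} .
\]
The left side of \eqref{eq:dl} is the expected total variation of a
spectral measure. As $\Lambda\uparrow\Omega$, the finite volume measures
converge weakly to it. Total variation is lower semicontinuous, so
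Fatou's lemma gives \eqref{eq:dl}.

\end{document}
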